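\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=28mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\g}{\mathfrak g}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\pf}[1]{\noindent\textbf{Proof of #1}.}
\newcommand{\done}{\hfill$\square$\medskip}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Electromagnetism with data on an arbitrary patch]{Uniqueness for the inverse problem in electromagnetism with data on an arbitrary boundary patch}
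\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the coefficients of the isotropic time-harmonic Maxwell equations are determined by measurements at one frequency on any nonempty open part of the boundary. They are not assumed to be known near the boundary. The domain is Lipschitz, and the coefficients are piecewise Lipschitz with unknown interfaces. The same measurements determine the inaccessible part of the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Consider a body $\Omega\subset\R^3$ filled with an isotropic medium of permeability $\mu$, permittivity $\varepsilon$ and conductivity $\sigma$. Fix a frequency $\omega>0$ and put $\gamma=\varepsilon+i\sigma/\omega$. The electric and magnetic fields in the body obey
\begin{equation}\label{maxwell}
\nabla\times H+i\omega\gamma E=0,\qquad \nabla\times E-i\omega\mu H=0.
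\end{equation}
The inverse problem with local data asks whether $\mu$ and $\gamma$ can be found when the fields are both applied and observed on one open part $\Gamma$ of $\partial\Omega$. We begin by describing the media and the data.

\begin{definition}\label{def:medium}
A \emph{split cylinder} is a set given in suitable orthonormal coordinates by $D=\{|x'|<r,\ |x_3|<r'\}$, together with the graph $\Sigma$ of a Lipschitz function $x_3=\varphi(x')$ with $\varphi(0)=0$ and $\sup|\varphi|<r'$. The origin is its \emph{centre}, and the two components of $D\setminus\Sigma$ are its \emph{sides}.

A triple $(\Omega,\mu,\gamma)$ is an \emph{admissible medium} if:
\begin{itemize}
\item $\Omega$ is a bounded, connected Lipschitz domain;
\item $\mu,\gamma\in L^\infty(\Omega;\C)$, and their real parts are bounded below by a positive constant;
\item there is a closed set $S$ of zero two-dimensional Hausdorff measure such that each point of $\overline\Omega\setminus S$ is the centre of a split cylinder, each side of which either lies outside $\Omega$, or lies in $\Omega$ with $\mu,\gamma$ Lipschitz on it.
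\end{itemize}
\end{definition}

All Lipschitz coefficients with positive real parts on $\overline\Omega$ are admissible. The definition also allows jumps across Lipschitz interfaces, whose edges and junctions go into $S$.

\begin{definition}\label{def:data}
Let $\Gamma$ be a nonempty open subset of $\partial\Omega$, and let $N$ be the outer unit normal. The \emph{local Cauchy data set} $C(\Omega,\mu,\gamma;\Gamma)$ consists of the pairs $(N\times E,\ N\times H|_\Gamma)$, where $E,H\in H(\Omega;\mathrm{curl})$ solve \eqref{maxwell} and $N\times E$ has compact support in $\Gamma$. Tangential traces are understood as distributions.
\end{definition}

This set is defined at every frequency, including the resonant ones. Our main result is the following.

\begin{theorem}\label{theo:main}
Let $\omega>0$, and let $(\Omega_j,\mu_j,\gamma_j)$, $j=1,2$, be admissible media. Let $\mathcal O\subset\R^3$ be open, with $\mathcal O\cap\Omega_1=\mathcal O\cap\Omega_2$ and $\Gamma:=\mathcal O\cap\partial\Omega_1\neq\emptyset$. If
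$$C(\Omega_1,\mu_1,\gamma_1;\Gamma)=C(\Omega_2,\mu_2,\gamma_2;\Gamma),$$
then $\Omega_1=\Omega_2$, and $\mu_1=\mu_2$, $\gamma_1=\gamma_2$ almost everywhere.
\end{theorem}

Brown, Marletta and Reyes \cite{BMR} proved uniqueness of the coefficients when $\Omega_1=\Omega_2$ is a $C^{1,1}$ domain, the coefficients are $C^{1,1}$, and the two pairs coincide in a neighbourhood of the whole boundary. Theorem \ref{theo:main} removes the last assumption and weakens the others. (The data in \cite{BMR} allow $N\times E$ to be supported in $\overline\Gamma$. Equality of those data implies equality of ours.) Since $\partial\Omega_j$ need not be connected, the theorem also recovers perfectly conducting obstacles buried in an unknown medium. It does not treat anisotropic media or Lipschitz-free classes such as general H\"older coefficients, and it gives no stability estimate.

The problem with full data was posed in \cite{SIC} and solved for regular coefficients by Ola, P\"aiv\"arinta and Somersalo \cite{OPS}; see also \cite{OS}. Caro and Zhou \cite{CZ} reached $C^1$ coefficients, and Pichler \cite{P} reached Lipschitz coefficients. With local data, Caro, Ola and Salo \cite{COS} and Caro \cite{Ca} required the inaccessible boundary to lie in a plane or a sphere. Chung, Ola, Salo and Tzou \cite{COST} treated partial data on sets determined by a Carleman weight. Wu and Yang \cite{WY} determined the boundary jets of smooth coefficients from an arbitrary patch. Deng, Liu and Liu \cite{DLL} recovered an obstacle together with a piecewise homogeneous medium.

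The partial data results above, and \cite{BMR}, have scalar counterparts in \cite{I07,KSU,AU}. For the scalar problem on an arbitrary patch, the linearized case was settled in \cite{DKSU}, and a result near the patch is given in \cite{UW}. The recent preprint \cite{OAI1} proves that one patch determines a smooth Riemannian metric, and hence a smooth conductivity; \cite{OAI2} adds a unitary connection. In the opposite direction, \cite{OAI3} shows that bounded measurable conductivities are not determined even by full data. We know of no earlier result for Maxwell's equations on a general domain and an arbitrary patch that assumes nothing about the coefficients near the boundary, even for smooth media.

The general scheme of our proof is that of \cite{OAI1}, although no result of that paper is used. One continues a mixed Green kernel up to a small distance from the diagonal. Its flux defines an operator $T$ taking solutions of the first equation to solutions of the second. One then controls $T$ at small scales by comparing the operators that raise and lower the degree of spherical harmonics. This comparison comes from tensor tomography \cite{PSU}, where it has also been combined with degree-dependent Carleman weights \cite{PS}. The use of Green functions on an enlarged domain goes back to \cite{LU}.

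The argument of \cite{OAI1} concerns scalar equations, and its bootstrap uses higher derivatives of the metric. We replace it by an argument that only uses sup norms of the lower-order terms. We expand $T$ in harmonic moments with respect to a Gaussian of variable width, and prove a weighted estimate for the resulting first-order system. Iterating this estimate shows that $T$ is multiplication by a matrix. The algebra of Maxwell's equations then forces this matrix to be the identity.

Section 2 collects the equations and their unique continuation properties. Section 3 states a local uniqueness theorem and constructs $T$. Section 4 introduces the special solutions and the moments of $T$, and Section 5 proves the weighted estimate. The local theorem is proved in Section 6 and Theorem \ref{theo:main} in Section 7.

\smallskip
\noindent\emph{Notation.} The dot product on $\C^m$ is bilinear, and \emph{symmetric} refers to the bilinear pairing $\int u\cdot u'$. We write $\norm{\cdot}_X$ for the norm of $L^2(X)$, $e_1,e_2,e_3$ for the standard basis, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. A \emph{Lipschitz pair} is a pair of Lipschitz functions $\mu,\gamma$ whose real parts have a positive lower bound.

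\section{The equations}

For $u=(E,H)$ put $\cM u=(\nabla\times H+i\omega\gamma E,\ \nabla\times E-i\omega\mu H)$. This operator is formally symmetric. A \emph{solution} is a field $u\in L^2_{\rm loc}$ with $\cM u=0$.

As in \cite{OS}, we use an elliptic system with eight components. For scalars $a,a'$ and vector fields $A,A'$, define
$$P(a,A,a',A')=(-\nabla\cdot A,\ \nabla a+\nabla\times A,\ -\nabla\cdot A',\ \nabla a'+\nabla\times A').$$
Then $P=\sum_jP_j\partial_j$, where the $P_j$ are real skew matrices with $P_iP_j+P_jP_i=-2\delta_{ij}$. In particular $P^2=-\Delta$.

Let $\mu,\gamma$ be a Lipschitz pair, and identify $u$ with $(0,E,0,H)$. Solutions satisfy $\nabla\cdot(\gamma E)=\nabla\cdot(\mu H)=0$, so
\begin{equation}\label{dirac}
|Pu|\le \ell\,|u|,\qquad \ell:=\sup\big(|\omega\mu|+|\omega\gamma|+|\nabla\mu/\mu|+|\nabla\gamma/\gamma|\big).
\end{equation}
By elliptic regularity, solutions lie in $W^{1,r}_{\rm loc}$ for all $r<\infty$. Their local $C^{1/2}$ norms are controlled by their $L^2$ norms on larger sets.

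We also need potentials. For $v=(a,A,a',A')$ let
$$Vv=(0,\ i\omega\mu A'+a\nabla\mu/\mu,\ 0,\ -i\omega\gamma A+a'\nabla\gamma/\gamma).$$
Direct substitution shows that $Pv=Vv$ holds if and only if $\nabla\cdot A=\nabla\cdot A'=0$ and
\begin{equation}\label{potentials}
E=A+\nabla\frac{a'}{i\omega\gamma},\qquad H=A'-\nabla\frac{a}{i\omega\mu}
\end{equation}
solve \eqref{maxwell}. For $Z\in H^2_{\rm loc}$ with values in $\C^8$, let $\pi Z$ be the field \eqref{potentials} formed from $v=PZ$. Thus $\pi Z$ is a solution wherever $\Delta Z+VPZ=0$.

Finally, let $\Theta$ be a conformal map that preserves orientation, with dilation factor $|\Theta'|$. Pulling back $E$ and $H$ as $1$-forms takes solutions to solutions, with coefficients $|\Theta'|\,\mu\circ\Theta$ and $|\Theta'|\,\gamma\circ\Theta$.

The next two lemmas are standard; compare \cite{J,BCT}. We include the proofs because the exact exponents will matter.

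\begin{lemma}\label{lem:three}
Let $\mu,\gamma$ be a Lipschitz pair on $B(z,r_3)$, with $4\ell r_3\le1$. Let $0<r_1<r<r_2<r_3$ and $\vartheta=\log(r/r_1)/\log(r_3/r_1)$. Write $B_r=B(z,r)$ and $A_{r,r'}=B_{r'}\setminus\overline{B_r}$.

i) If $0<\beta<1-\vartheta$, solutions on $B_{r_3}$ satisfy $\norm u_{B_r}\le C\norm u_{B_{r_1}}^\beta\norm u_{B_{r_3}}^{1-\beta}$.

ii) If $0<\alpha<\vartheta$, solutions on $A_{r_1,r_3}$ satisfy $\norm u_{A_{r,r_2}}\le C\norm u_{A_{r_2,r_3}}^\alpha\norm u_{A_{r_1,r_3}}^{1-\alpha}$.
\end{lemma}

\begin{lemma}\label{lem:ucp}
Let $X$ be a connected open subset of an admissible medium. A solution on $X$ that vanishes on a nonempty open subset vanishes on $X$.
\end{lemma}

\pf{Lemma \ref{lem:three}} Take $z=0$. We have $(\sum x_iP_i)P=-(x\cdot\nabla-\mathcal K)$, where $\mathcal K=\sum_{i<j}P_iP_j(x_i\partial_j-x_j\partial_i)$. The operator $\mathcal K$ is self-adjoint on the sphere and preserves each space of spherical harmonics. If $\mathcal Kf=\lambda f$, then $|x|^\lambda f$ is harmonic, so $\lambda\in\mathbb Z$. The Fourier transform in $\log|x|$ therefore gives
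$$\big\||x|^\tau w\big\|\le2\big\||x|^{\tau+1}Pw\big\|,\qquad \tau\in\mathbb Z,$$
for $w\in H^1$ with compact support in $\R^3\setminus0$. Apply this to $u$ times a radial cutoff that varies only near the radii $r_1$ and $r_3$. The term coming from \eqref{dirac} is absorbed. For i), place the inner transition just inside $r_1$ and optimize over $\tau\le0$. For ii), place it just outside $r_1$ and optimize over $\tau\ge0$.
\done

\pf{Lemma \ref{lem:ucp}} For Lipschitz pairs this follows from Lemma \ref{lem:three} i) along a chain of balls. Suppose now that a solution vanishes on an open subset of a split cylinder. Then it vanishes on one side. Hence it also solves the system whose coefficients are a Lipschitz extension of those on the other side, and so it vanishes in the whole cylinder. It remains to note that $X\setminus S$ is connected, since $S$ is closed and has zero two-dimensional measure.
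\done

\section{A transfer operator}

The main work of the paper is the following local statement.

\begin{theorem}\label{theo:local}
Let $D$ be a ball with centre $p$, and let $U\subset D$ be a ball with $p\in\partial U$. Let $\mu_j,\gamma_j$, $j=1,2$, be Lipschitz pairs on $D$ that agree on $U$. Suppose there are bounded symmetric operators $\cR_j$ on $L^2(D;\C^6)$ such that $\cM_j\cR_jf=f$ in $D$ for all $f$, and $\cR_1f=\cR_2f$ on $U$ for all $f$ supported in $U$. Then the two pairs agree near $p$.
\end{theorem}

In this section we reduce it to a statement about an operator that is almost local. Put
$$\cA=\{1/4<|x|<2\},\qquad \cA'=\{1/3<|x|<5/3\}.$$

\begin{proposition}\label{prop:transfer}
Assume the hypotheses of Theorem \ref{theo:local}, and let $0<\eta<1/20$. There is an orientation-preserving conformal map $\Theta:\cA\to D$ with $\Theta(e_3)=p$ such that, after pulling back by $\Theta$, both pairs have $\ell\le20$ and the following holds. There is a linear map $T$ from solutions of the first system on $\cA$ to solutions of the second system on $\cA'$, with
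\begin{equation}\label{transfer}
|Tu(y)|\le C_T\sup_{B(y,\eta)}|u|\quad(y\in\cA'),\qquad Tu(y)=u(y)\quad(1<|y|<5/3).
\end{equation}
\end{proposition}

Call a $6\times6$ matrix function $K(x,y)$ a \emph{bisolution} if its columns solve the first system in $x$ and its rows solve the second system in $y$. Interior estimates in each variable show that $L^2$ bisolutions are continuous. The next lemma is a version of the classical cross theorem, proved by the method of doubly orthogonal bases; see \cite{Z,OAI1}.

\begin{lemma}\label{lem:cross}
Let $X,Y\subset D$ be connected open sets. Let $A,X'\subset X$ and $B\subset Y'\subset Y$ be nonempty and open. Suppose that solutions $u$ of the first system on $X$ and $v$ of the second system on $Y$ satisfy
$$\norm u_{X'}\le C\norm u_A^\alpha\norm u_X^{1-\alpha},\qquad \norm v_{Y'}\le C\norm v_B^\beta\norm v_Y^{1-\beta},$$
where $\alpha,\beta\in(0,1)$ and $\alpha+\beta>1$. If $K$ is an $L^2$ bisolution on $(X\times B)\cup(A\times Y)$, then there is a bisolution on $X'\times Y'$ that equals $K$ on $X'\times B$.
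\end{lemma}

\pf{Lemma \ref{lem:cross}} Let $\mathcal S$ be the Hilbert space of $L^2$ solutions on $X$. The restriction $R:\mathcal S\to L^2(A)$ is injective by Lemma \ref{lem:ucp}. Hence $\mathcal S=\bigoplus_{n\ge0}\mathcal S_n$, where $\mathcal S_n$ is the spectral subspace of $R^*R$ for $(4^{-n-1},4^{-n}]$. The spaces $R\mathcal S_n$ are closed and mutually orthogonal. Let $Q_n$ be the orthogonal projection onto $R\mathcal S_n$, and set
$$K_n(\cdot,y)=(R|_{\mathcal S_n})^{-1}Q_n\big(K(\cdot,y)|_A\big),\qquad y\in Y.$$
This is a bisolution on $X\times Y$, with $\norm{K_n}_{X\times Y}\le C2^n$. For $y\in B$ it is the component of $K(\cdot,y)$ in $\mathcal S_n$, so $\norm{K_n}_{X\times B}\le C$. By H\"older's inequality, the two assumed estimates extend to solutions with values in a Hilbert space. They give
$$\norm{K_n}_{X'\times Y'}\le C2^{-n\alpha}\norm{K_n}_{X\times Y'}\le C2^{-n(\alpha+\beta-1)}.$$
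The sum $\sum K_n$ is the required bisolution.
\done

\pf{Proposition \ref{prop:transfer}} By interior estimates and symmetry, $\cR_j$ has a continuous kernel $G_j(x,y)=G_j(y,x)^t$ off the diagonal, which solves the $j$th system in each variable. Also $G_1=G_2$ on $U\times U$.

Let $X,Y$ be disjoint connected open sets, both meeting $U$. Call $X\times Y$ \emph{good} if it carries a bisolution $K$ that equals $G_1$ on some nonempty open subset of $U\times U$. Unique continuation in one variable and then in the other gives
\begin{equation}\label{good}
K(\cdot,y)=G_1(\cdot,y)\quad(y\in Y\cap U),\qquad K(x,\cdot)=G_2(x,\cdot)\quad(x\in X\cap U).
\end{equation}

\emph{Step 1.} Fix $\rho>0$ much smaller than $1/\ell$ and than the radius of $U$. Take
$$X=\{\rho<|x-p|<6\rho\},\qquad X'=\{2\rho<|x-p|<5\rho\},\qquad A=X\cap U.$$
A chain of balls gives the first inequality of Lemma \ref{lem:cross} for some $\alpha>0$. Let $B\subset U$ be the ball of radius $\rho/4$ with $p\in\partial B$. Let $Y$ and $Y'$ be the concentric balls of radii $\rho/2$ and $\rho'$. If $\rho'>\rho/4$ is close enough to $\rho/4$, Lemma \ref{lem:three} i) gives the second inequality with $\beta>1-\alpha$. Apply Lemma \ref{lem:cross} with $K=G_1$ on $X\times B$ and $K=G_2$ on $A\times Y$. We find that $\{2\rho<|x-p|<5\rho\}\times B(p,2\rho_1)$ is good for some $0<\rho_1<\rho$.

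\emph{Step 2.} Fix $1<r'<r<50$. We claim that for small $h>0$, and for every $z$ with $|z-p|\le11h$ and $B(z,h)\subset U$, the product
\begin{equation}\label{product}
\{rh<|x-z|<50h\}\times B(z,r'h)
\end{equation}
is good. Apply Lemma \ref{lem:cross} with
$$X=\{h<|x-z|<4\rho\},\quad A=\{3\rho<|x-z|<4\rho\},\quad Y=B(z,\rho_1),\quad B=B(z,h'),$$
where $h'<h$ is close to $h$. Use $G_1$ on $X\times B$ and the kernel of Step 1 on $A\times Y$. By Lemma \ref{lem:three}, we may take $\alpha$ and $1-\beta$ arbitrarily close to
$$\frac{\log r}{\log(4\rho/h)}\qquad\text{and}\qquad\frac{\log r'}{\log(\rho_1/h)},$$
respectively. The first number is the larger one when $h$ is small, which proves the claim. Exchanging the two systems and transposing shows that \eqref{product} is also good with its factors exchanged.

\emph{Step 3.} Use coordinates of unit length $h$, with $p=0$ and with $e_3$ the outer normal of $U$. Let $z_1=-10e_3$, $z_2=z_1+e_1$ and $z_3=z_1+e_2$. For small $h$, the ball $U$ contains each $B(z_i,1)$ and the disc $\{x_3=-10,\ |x|\le100\}$.

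The three distances $|x-z_i|$ determine a point $x\in\overline{B(0,8)}$, and they lie in $[2,19]$. Hence, given $0<\eta'<1$, the compact set
$$\{(x,y):\ |x|,|y|\le8,\ |x-y|\ge\eta'/2\}$$
is covered by finitely many products from Step 2 with centres $z_i$. Choose $h$ so small that all of them are good.

Their kernels agree on overlaps. Indeed, let $X_1\times Y_1$ and $X_2\times Y_2$ be two of the products, and let $y\in Y_1\cap Y_2$. The set $X_1\cap X_2$ is invariant under rotation about a line in the plane $x_3=-10$, so each of its components meets $U$. There both kernels equal $G_2(\cdot,y)$ by \eqref{good}, and Lemma \ref{lem:ucp} applies. We obtain a single bisolution $K$ near the compact set.

For $|y|<7$ and a solution $u$ of the first system on $B(y,\eta')$, define
$$Tu(y)=\int K(x,y)^t\,\cM_1(\vartheta u)(x)\,dx,$$
where $\vartheta\in C_c^\infty(B(y,\eta'))$ equals $1$ near $\overline{B(y,\eta'/2)}$. By symmetry of $\cM_1$, the result does not depend on $\vartheta$. The same $\vartheta$ serves for all nearby $y$, so $Tu$ solves the second system. Clearly $|Tu(y)|\le C_T\sup_{B(y,\eta')}|u|$. For $y\in U$, \eqref{good} gives $Tu(y)=\cR_1\cM_1(\vartheta u)(y)$. This equals $u(y)$, by transposing $\cM_1\cR_1=I$.

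\emph{Step 4.} In the coordinates of Step 3 put $\Theta(x)=-e_3+(x_1,-x_2,x_3)/|x|^2$. This map is conformal and preserves orientation. It sends $e_3$ to $p$, $\cA$ into $B(0,5)$, and $\{|x|>1\}$ into $B(-e_3,1)\subset U$. If $\eta'$ is a small fixed multiple of $\eta$, the pullback of $T$ satisfies \eqref{transfer}. The total dilation factor is $h|x|^{-2}$, so the new coefficients have $\ell\le16+O(h)$.
\done

\noindent\emph{Notation.} Until the end of Section 6 we work in the setting of Proposition \ref{prop:transfer}. Constants $C$ are absolute. Constants $C_T$ may depend on $T$, $\eta$ and the coefficients. The operators $V$ and $\pi$ refer to the first pair, and
$$\cL Z=\Delta Z+1_{\cA}VPZ\qquad\text{on }\R^3.$$

\section{The special solutions}

Let $d\g=(2\pi)^{-3/2}e^{-|\xi|^2/2}d\xi$ and $\cF=L^2(\R^3,\g)$, with norm $\norm\cdot_\g$. The same letters denote the vector and matrix valued versions. Put
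$$c_j=\partial_{\xi_j},\qquad c_j^*=\xi_j-\partial_{\xi_j},\qquad \cN=\sum c_j^*c_j=\xi\cdot\nabla-\Delta,\qquad \Delta^*=\sum (c_j^*)^2.$$
Then $[c_i,c_j^*]=\delta_{ij}$ and $[\Delta,\Delta^*]=4\cN+6$. The harmonic functions in $\cF$ form the closed subspace $\cH=\bigoplus_k\cH_k$. Here $\cH_k$ consists of the homogeneous harmonic polynomials of degree $k$, and $\cN=k$ on $\cH_k$.

Let $\Pi$ be the orthogonal projection onto $\cH$, and let $b_j=\Pi c_j^*:\cH_k\to\cH_{k+1}$. These are the adjoints of the $c_j$ on $\cH$, so they commute and $\sum b_j^2=0$. For $q,q'\in\cH_k$ the commutation relations give
\begin{gather}
c_j^*q=b_jq+\Delta^*(2\cN+3)^{-1}c_jq,\label{split}\\
\langle b_jq,b_iq'\rangle=\delta_{ij}\langle q,q'\rangle+\langle c_iq,c_jq'\rangle-\tfrac2{2k+1}\langle c_jq,c_iq'\rangle.\label{gram}
\end{gather}
We have $\sum_j\norm{c_jq}_\g^2=k\norm q_\g^2$ and $\norm{b_jq}_\g^2\le(k+1)\norm q_\g^2$. For a real unit vector $e$, \eqref{gram} gives $\norm{(e\cdot b)q}_\g^2=\norm q_\g^2+\frac{2k-1}{2k+1}\norm{(e\cdot c)q}_\g^2$. Taking adjoints and using induction on $k$, we get
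\begin{equation}\label{real}
\norm{(e\cdot c)q}_\g^2\le\frac{k^2}{2k-1}\norm q_\g^2.
\end{equation}
Also $q(\xi)=(\xi\cdot c)^kq/k!$, so that
\begin{equation}\label{point}
|q(\xi)|\le|\xi|^k\norm q_\g/\sqrt{k!},\qquad \xi\in\C^3.
\end{equation}
For a function $Z$ on $\R^3$ write $Z_{y,s}(\xi)=Z(y+\xi/s)$.

\begin{lemma}\label{lem:special}
There is an absolute constant $s_0\ge30$ with the following property. Let $s\ge s_0$, $y\in\R^3$, $q\in\cH$ and $f\in L^2(\cA)$. There is a unique $Z\in H^2_{\rm loc}(\R^3;\C^8)$ with $\cL Z=f$, $Z_{y,s}\in\cF$ and $\Pi Z_{y,s}=q$. It satisfies
\begin{equation}\label{special}
\norm{Z_{y,s}-q}_\g+\norm{(\cN+1)^{-1/2}\Delta Z_{y,s}}_\g\le Cs^{-1}\norm q_\g+C\norm{f_{y,s}}_\g.
\end{equation}
When $f=0$, write $Z=\cZ_{y,s}q$. If $q$ is a polynomial, then $\cZ_{y,s}q$ and its gradient grow at most exponentially. For every $l$, the map $\cZ_{y,s}(\cN+1)^l$ extends to a bounded operator $\cH\to H^2(\cA)$ that depends smoothly on $(y,s)$.
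\end{lemma}

\pf{Lemma \ref{lem:special}} Let $W=Z_{y,s}$ and $\beta=\norm{\langle\xi\rangle^{-1}\Delta W}_\g$. This is finite because $\Delta W$ has compact support. We use two inequalities:
$$\norm{W-\Pi W}_\g\le C\norm{(\cN+1)^{-1/2}\Delta W}_\g\le C\beta,\qquad \norm{\langle\xi\rangle^{-1}\nabla W}_\g\le C(\norm W_\g+\beta).$$
The first follows from $\Delta\Delta^*\ge4\cN+6$ and from the dual of $\norm{\langle\xi\rangle w}_\g\le C\norm{(\cN+1)^{1/2}w}_\g$. The second follows by integrating $\Delta W\cdot\overline W\langle\xi\rangle^{-2}$ by parts against $\g$. The equation gives $|\Delta W|\le Cs^{-1}|\nabla W|+|f_{y,s}|$. Hence $\beta\le Cs^{-1}(\norm q_\g+\beta)+\norm{f_{y,s}}_\g$. For large $s$ this proves \eqref{special} and uniqueness.

For existence, let $\Phi(x)=-1/(4\pi|x|)$, and let $q_{ki}$ be a real orthonormal basis of $\cH_k$. The function $-q_{ki}(\xi)\int_0^1t^{2k}e^{-t^2|\xi|^2/2}dt$ decays at infinity and has Laplacian $q_{ki}e^{-|\xi|^2/2}$. Therefore $\Pi\,\Phi(\cdot-\xi')$ equals
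$$J(\xi,\xi')=-(2\pi)^{-3/2}\sum_{k,i}q_{ki}(\xi)q_{ki}(\xi')\int_0^1t^{2k}e^{-t^2\xi'\cdot\xi'/2}\,dt.$$
By \eqref{point}, $J$ is entire, and it grows at most exponentially in $\xi$ for bounded $\xi'$. Let $\mathcal G_{y,s}$ be the operator with kernel $\Phi(x-x')-sJ(s(x-y),s(x'-y))$, acting on $L^2(\cA)$. We seek
$$Z=q(s(\cdot-y))+\mathcal G_{y,s}g,\qquad g\in L^2(\cA).$$
Then $\Delta Z=g$ and $\Pi Z_{y,s}=q$. The equation $\cL Z=f$ becomes
$$(I+VP\mathcal G_{y,s})g=f-VP[q(s(\cdot-y))]\qquad\text{in }L^2(\cA).$$
The operator $VP\mathcal G_{y,s}$ is compact and smooth in $(y,s)$. The operator on the left is injective by uniqueness, so it is invertible. The remaining assertions follow from this formula and \eqref{point}.
\done

For matrix valued $m\in\cH$ and vector valued $W\in\cF$, put $(m,W)=\int mW\,d\g$. For $y\in\cA'$ and $s\ge s_0$, define the \emph{moments} $m(y,s)\in\cH\otimes\C^{8\times8}$ of $T$ by
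\begin{equation}\label{moments}
T\pi Z(y)=(m(y,s),Z_{y,s})\qquad\text{whenever }\cL Z=0,\ Z_{y,s}\in\cF.
\end{equation}
Lemma \ref{lem:special} shows that $m(y,s)$ exists and is unique.

\begin{proposition}\label{prop:moments}
For every $l$, the function $(\cN+1)^lm$ is smooth in $s$ and of class $H^1_{\rm loc}$ in $y$. It remains in $H^1_{\rm loc}$ when $s$ is replaced by a smooth function of $y$. For almost every $y$ and all $s\ge s_0$,
\begin{gather}
\Big\|\sum_jP_j(\partial_{y_j}+sb_j)m\Big\|_\g\le C\norm m_\g,\label{eqy}\\
\norm{(s\partial_s-\cN)m}_\g\le Cs^{-1}\norm{(\cN+1)^{1/2}m}_\g.\label{eqs}
\end{gather}
Moreover,
\begin{equation}\label{apriori}
\norm m_\g\le C_Te^{\eta^2s^2}\quad(y\in\cA'),\qquad \norm m_\g\le C_Ts^2\quad(1<|y|<5/3).
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop:moments}} Let $u_n$ be an orthonormal basis of the $L^2$ solutions on $\cA$. By \eqref{transfer}, $\sum_n|Tu_n(y)|^2$ is bounded. By \eqref{dirac} and interior estimates, $y\mapsto(Tu_n(y))_n$ is then an $\ell^2$-valued function of class $H^1_{\rm loc}$. The moments are obtained by composing this function with $\pi\cZ_{y,s}$, so their regularity follows from Lemma \ref{lem:special}.

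Fix $(y,s)$ and a harmonic polynomial $q$. Put $Z=\cZ_{y,s}q$ and $W=Z_{y,s}$. For this fixed $Z$, \eqref{moments} holds at all nearby parameter values, and we may differentiate it. We have $\partial_{y_j}Z_{y,s}=sc_jW$ and $s\partial_sZ_{y,s}=-(\cN+\Delta)W$. With \eqref{split}, this gives
\begin{align*}
\partial_{y_j}T\pi Z(y)&=((\partial_{y_j}+sb_j)m,q)+s\,((2\cN+3)^{-1}c_jm,\Delta W),\\
0&=((s\partial_s-\cN)m,q)-(m,\Delta W).
\end{align*}
By \eqref{special}, the last terms are bounded by $C\norm m_\g\norm q_\g$ and $Cs^{-1}\norm{(\cN+1)^{1/2}m}_\g\norm q_\g$, respectively. By \eqref{dirac} for the second system, $|PT\pi Z(y)|\le20|(m,q)|$. Since the polynomials are dense in $\cH$, we obtain \eqref{eqy} and \eqref{eqs}.

Interior estimates for $\pi Z$ and $Z$ give
\begin{equation}\label{localbound}
\sup_{B(y,\eta)}|\pi Z|\le C_T\norm Z_{B(y,2\eta)}\le C_Te^{\eta^2s^2}\norm{Z_{y,s}}_\g.
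\end{equation}
The same estimates on balls of radius $1/s$ give $|\pi Z(y)|\le C_Ts^2\norm{Z_{y,s}}_\g$. Now \eqref{apriori} follows from \eqref{transfer} and \eqref{special}.
\done

\section{A weighted estimate}

This section does not involve the coefficients. Let $\kappa,M\ge1$, and let $\chi$ be a smooth function on $\overline{B(0,3)}$ with
\begin{equation}\label{chi}
\nabla^2\chi\ge I,\qquad |\partial^\beta\chi|\le C_\beta M^{|\beta|}\quad(|\beta|\ge1),
\end{equation}
where the $C_\beta$ are absolute. Put $s=e^\chi$. We consider functions $n(y)=\sum_kn_k(y)$ with values in $\cH\otimes\C^{8\times8}$. The norm $\norm\cdot$ and the inner product are those of $L^2(dy;\cH)$. On the component of degree $k$, set
$$\nu=k+\kappa,\qquad \sD_j=\partial_{y_j}-\nu\,\partial_j\chi,\qquad \Lambda=s\sqrt{k+1}.$$
The operators $\sD_j+sb_j$ commute with one another. Hence
$$\mathbb D=\sum_jP_j(\sD_j+sb_j)\qquad\text{satisfies}\qquad -\mathbb D^2=\mathbb P:=\sD^2+2s\,b\cdot\sD,$$
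where $\sD^2=\sum\sD_j^2$.

\begin{proposition}\label{prop:weighted}
If $n\in H^1$ has compact support in $B(0,2)$ and $\cN n\in L^2$, then
$$\kappa\norm n^2\le C\norm{\mathbb Dn}^2+C_\kappa M^{12}\norm{s^{-1}(\cN+1)^{1/2}n}^2.$$
Here $C$ is absolute and $C_\kappa$ depends only on $\kappa$.
\end{proposition}

We first treat a single degree, and then the second-order operator $\mathbb P$.

\begin{lemma}\label{lem:degree}
Let $u\in C_c^\infty(B(0,3))$ take values in $\cH_k$, and put $G(u)=\norm{b\cdot\sD u}^2-\norm{c\cdot\sD^*u}^2$. Then
$$\nu(k+1)\norm u^2\le G(u),\qquad \mathcal E(u):=\norm{\nabla u}^2+M^2\nu^2\norm u^2\le C\kappa M^2G(u).$$
\end{lemma}

\begin{lemma}\label{lem:second}
Let $\epsilon=\epsilon_0/(\kappa M^3)$, where $\epsilon_0>0$ is a sufficiently small absolute constant. Put $O_k=\{y\in B(0,3):\nu<16\epsilon^2s^2\}$. If each $n_k\in H^2$ has compact support in $O_k$, then $\kappa\norm n^2\le\norm{\Lambda^{-1}\mathbb Pn}^2$.
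\end{lemma}

Only finitely many of the sets $O_k$ are nonempty.

\medskip
\pf{Lemma \ref{lem:degree}} We have $[\sD_i^*,\sD_j]=2\nu\chi_{ij}$. Put
$$Q=2\nu\sum_{i,j}\langle\chi_{ij}c_iu,c_ju\rangle,\qquad Q'=2\nu\langle(\Delta\chi)u,u\rangle.$$
Convexity gives $2\nu k\norm u^2\le Q\le kQ'$, and we have $\norm{\sD u}^2=\norm{\sD^*u}^2+Q'$. Integration by parts gives
\begin{gather*}
\sum_{i,j}\langle c_i\sD_ju,c_j\sD_iu\rangle=\norm{c\cdot\sD^*u}^2+Q,\\
\norm{c\cdot\sD u}^2=\sum_{i,j}\langle c_i\sD_j^*u,c_j\sD_i^*u\rangle+Q\le k\norm{\sD^*u}^2+kQ'=k\norm{\sD u}^2.
\end{gather*}
By \eqref{gram} and the first identity,
\begin{equation}\label{G}
G(u)=\norm{\sD u}^2-\tfrac2{2k+1}\norm{c\cdot\sD u}^2+Q.
\end{equation}
For $k\ge1$ we get $G(u)\ge Q\ge\nu(k+1)\norm u^2$. For $k=0$ we get $G(u)=\norm{\sD u}^2\ge Q'\ge6\nu\norm u^2$. This proves the first assertion.

Plancherel's theorem and \eqref{real} give $\frac2{2k+1}\norm{c\cdot\nabla u}^2\le\frac23\norm{\nabla u}^2$. Hence
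$$\tfrac2{2k+1}\norm{c\cdot\sD u}^2\le\tfrac34\norm{\nabla u}^2+CM^2\nu^2\norm u^2.$$
Since $\Delta\chi\ge0$, we have $\norm{\sD u}\ge\norm{\nabla u}$. So \eqref{G} yields $\mathcal E(u)\le4G(u)+CM^2\nu^2\norm u^2$. Finally $\nu\le\kappa(k+1)$, and the first assertion completes the proof.
\done

\pf{Lemma \ref{lem:second}} We may assume that $n$ is smooth. Put $u_k=n_k/\sqrt{k+1}$ and $\rho_k=\sqrt{(k+1)/(k+2)}$, with $\rho_{-1}=0$. Write $\sD_{(k)}$ for $\sD$ on degree $k$. Then
$$(\Lambda^{-1}\mathbb Pn)_k=s^{-1}\sD_{(k)}^2u_k+2\rho_{k-1}\,b\cdot\sD_{(k-1)}u_{k-1}.$$
We compare this with
$$w_k=s^{-1}\sD_{(k)}^{*2}u_k+2\rho_k\,c\cdot\sD_{(k+1)}^*u_{k+1}.$$
Expand both squared norms, and use $\rho_k\ge\rho_{k-1}$ and $\rho_k^2\ge1/2$. This gives
\begin{equation}\label{compare}
\norm{\Lambda^{-1}\mathbb Pn}^2-\norm w^2\ge\sum_k\Big(2G(u_k)+\langle I_ku_k,u_k\rangle+4\rho_k\operatorname{Re}\sum_j\langle u_{k+1},b_jJ_{kj}u_k\rangle\Big),
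\end{equation}
where $I_k$ and $J_{kj}$ are the scalar differential operators
\begin{align*}
I_k&=\sD_{(k)}^{*2}s^{-2}\sD_{(k)}^2-\sD_{(k)}^2s^{-2}\sD_{(k)}^{*2},\\
J_{kj}&=\sD_{(k+1)}^{*2}s^{-1}\sD_{(k),j}-\sD_{(k+1),j}\,s^{-1}\sD_{(k)}^{*2}.
\end{align*}

Regard these as polynomials in $(\nabla,\nu)$, with $\nu=k+\kappa$. In each of them the terms of top total degree cancel. Therefore $J_{kj}$ is a sum of terms $s^{-1}a\,\nu^i\partial^\beta$ with $i+|\beta|\le2$. By \eqref{chi}, $|a|+M^{-1}|\nabla a|\le CM^{3-|\beta|}$. Likewise, $I_k$ is a sum of terms $s^{-2}a\,\nu^i\partial^\beta$ with $i+|\beta|\le3$ and $|a|+M^{-1}|\nabla a|\le CM^{4-|\beta|}$. The terms of $I_k$ with $|\beta|=3$ cancel too, because a real, formally self-adjoint scalar operator has even order.

Integrate by parts once in the terms with $|\beta|=2$. Since $\sqrt\nu\le4\epsilon s$ on the support of $u_k$, we obtain
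$$|\langle I_ku_k,u_k\rangle|\le CM^2\epsilon^2\mathcal E(u_k),\qquad |\langle u_{k+1},b_jJ_{kj}u_k\rangle|\le CM\epsilon\big(\mathcal E(u_k)+\mathcal E(u_{k+1})\big).$$
By Lemma \ref{lem:degree}, the sum of these errors is at most $C\epsilon_0\sum G(u_k)$. For small $\epsilon_0$, the right side of \eqref{compare} is thus at least $\sum G(u_k)\ge\sum\nu\norm{n_k}^2\ge\kappa\norm n^2$.
\done

\pf{Proposition \ref{prop:weighted}} Let $\vartheta:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\vartheta_k=\vartheta(\nu/(\epsilon s)^2)$, $n'=\sum\vartheta_kn_k$ and $f=\mathbb Dn'$. We have
$$|1-\vartheta_k|+|\nabla\vartheta_k|+\Lambda|\vartheta_{k+1}-\vartheta_k|\le C\epsilon^{-2}\sqrt\nu/s.$$
Hence $\norm{n-n'}+\norm{f}\le\norm{\mathbb Dn}+C_\kappa M^6\norm{s^{-1}(\cN+1)^{1/2}n}$, and the bound on $\norm{n-n'}$ alone does not involve $\norm{\mathbb Dn}$. It is therefore enough to prove $\kappa\norm{n'}^2\le C\norm f^2$.

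The component $f_k$ is supported in $B(0,2)\cap\{\nu\le4\epsilon^2s^2\}$. On $O_k$ we have $\nu M\le4\epsilon_0\Lambda$. Taking $\epsilon_0$ small, we get
$$\nu|\nabla\chi|\le\Lambda/2,\qquad M\le\Lambda,\qquad \sqrt\kappa\le\Lambda\qquad\text{on }O_k.$$
For $w\in H_0^1(O_k)$,
$$\operatorname{Re}\langle(\Lambda^2-\sD^2)w,w\rangle=\norm{\nabla w}^2-\norm{\nu|\nabla\chi|w}^2+\norm{\Lambda w}^2.$$
The Lax--Milgram lemma thus gives $w_k\in H_0^1(O_k)$ with
$$(\Lambda^2-\sD^2)w_k=\sum_jP_j\sD_jf_k,\qquad \norm{\nabla w_k}+\norm{\Lambda w_k}\le C\norm{f_k}.$$
Choose $\psi_k\in C_c^\infty(O_k)$ equal to $1$ near the support of $f_k$, with $|\partial^\beta\psi_k|\le CM^{|\beta|}$ for $|\beta|\le2$. A fixed cutoff times $\vartheta(\nu/(5\epsilon^2s^2))$ will do. Let $w'=\sum\psi_kw_k$. Since $\mathbb Pn'=-\mathbb Df$, the terms containing $\sD_jf$ cancel, and
$$\mathbb P(n'-w')=-s\sum_jP_jb_jf-\Lambda^2w'-\sum_k[\sD^2,\psi_k]w_k-2s\,b\cdot\sD w'.$$
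It follows that $\norm{\Lambda^{-1}\mathbb P(n'-w')}\le C\norm f$, and that $n'-w'\in H^2$ by elliptic regularity. Lemma \ref{lem:second} gives $\kappa\norm{n'-w'}^2\le C\norm f^2$. Also $\kappa\norm{w'}^2\le\norm{\Lambda w'}^2\le C\norm f^2$, and the proof is complete.
\done

\section{Local uniqueness}

We now improve the first bound in \eqref{apriori} to a polynomial one.

\begin{proposition}\label{prop:growth}
If $\eta$ is a sufficiently small absolute constant, there are $\delta>0$ and a sequence $s_j\to\infty$ such that
\begin{equation}\label{growth}
s_j^{-5/2}\norm{m(y,s_j)}_\g\longrightarrow0
\end{equation}
for almost every $y$ with $1-\delta<|y|^2<1$.
\end{proposition}

\begin{lemma}\label{lem:vanish}
Let $y$ be close to the unit sphere and satisfy \eqref{growth}. If $u$ solves the first system on $\cA$ and $u(y)=0$, then $Tu(y)=0$.
\end{lemma}

\pf{Proposition \ref{prop:growth}} \emph{Step 1: choice of $\kappa$.} Let $\chi$ satisfy \eqref{chi}, with $s=e^\chi\ge s_0$. Let $\theta\in C_c^\infty(\cA')$, and put $n(y)=\theta s^\kappa m(y,s(y))$. Then
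$$(\sD_j+sb_j)n=(\partial_j\theta)s^\kappa m+\theta s^\kappa\big[(\partial_{y_j}+sb_j)m+(\partial_j\chi)(s\partial_s-\cN)m\big].$$
By \eqref{eqy} and \eqref{eqs},
$$\norm{\mathbb Dn}\le C\norm n+CM\norm{s^{-1}(\cN+1)^{1/2}n}+C\norm{|\nabla\theta|s^\kappa m},$$
with $C$ independent of $\kappa$. Fix $\kappa$ so large that the first term is absorbed in Proposition \ref{prop:weighted}. Thus $\kappa$ is absolute, and
\begin{equation}\label{absorbed}
\norm n^2\le CM^{12}\norm{s^{-1}(\cN+1)^{1/2}n}^2+C\norm{|\nabla\theta|s^\kappa m}^2.
\end{equation}
Put $d=\kappa+2$, $\delta=1/(36d)$ and
$$F(y,\tau)=\tau^\kappa\norm{m(y,\sqrt\tau)}_\g^2,\qquad \tau\ge s_0^2.$$
After increasing $s_0$, \eqref{eqs} gives
\begin{equation}\label{monotone}
\partial_\tau F\ge\tfrac12\tau^{\kappa-1}\norm{(\cN+1)^{1/2}m}_\g^2\ge0.
\end{equation}
By \eqref{apriori}, $F\le C_T\tau^d$ for $1<|y|<5/3$.

\emph{Step 2: one improvement.} For $1/4\le t\le1/2$, let $\mathrm H(t,M,Q)$ denote the statement
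$$\int_{t<|y|^2<1}F(y,\tau)\,dy\le Q\exp(M^{-13}\tau)\qquad\text{for all }\tau\ge s_0^2.$$
Assume it holds, with $M\ge M_0$ and $M_0$ a large absolute constant. For $\lambda\ge\lambda_0\ge s_0^2$, take
$$s(y)^2=\lambda e^{|y|^2}+\lambda_0e^{M(|y|^2-t)}.$$
Then $\chi=\log s$ has the form $\phi(|y|^2)$, with $\phi'\ge1/2$, $\phi''\ge0$ and $|\phi^{(i)}|\le C_iM^i$. So \eqref{chi} holds, uniformly in $\lambda$, $\lambda_0$ and $t$.

Let $\theta$ be a cutoff supported in $t\le|y|^2\le1+2\delta$ and equal to $1$ for $t+1/M\le|y|^2\le1+\delta$, with $|\nabla\theta|\le CM$ on the inner transition layer and $|\nabla\theta|\le C$ on the outer one. On the inner layer $s^2\le6\lambda$. On the outer layer $s^2\le9\lambda e^{M(1+2\delta-t)}$.

Put $I(\lambda)=\norm n^2=\int\theta^2F(y,s(y)^2)\,dy$. By \eqref{monotone}, $I'(\lambda)\ge\frac12\norm{s^{-1}(\cN+1)^{1/2}n}^2$. Thus \eqref{absorbed} becomes
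$$I(\lambda)\le LI'(\lambda)+CM^2Q\exp(6M^{-13}\lambda)+C_T\lambda^de^{dM(1+2\delta-t)},\qquad L=CM^{12}.$$
For fixed $M$ and $\lambda_0$, monotonicity and $\mathrm H(t,M,Q)$ give $I(\lambda)=O(\exp(3M^{-13}\lambda))$ as $\lambda\to\infty$. If $M_0$ is large, then $6M^{-13}\le1/(2L)$. We may therefore multiply by $e^{-\lambda/L}$ and integrate from $\lambda_0$ to $\infty$, which bounds $I(\lambda_0)$.

Let $t+1/M\le t'<1$. For $|y|^2>t'$ we have $s^2\ge\lambda_0e^{M(t'-t)}$. By monotonicity again,
\begin{equation}\label{step}
\int_{t'<|y|^2<1}F\big(y,\lambda_0e^{M(t'-t)}\big)\,dy\le\Big(CM^2Q+C_TM^{13d}e^{dM(1+2\delta-t)}\Big)\exp(6M^{-13}\lambda_0).
\end{equation}
Here we used $(\lambda_0+L)^d\le CM^{13d}\exp(M^{-13}\lambda_0)$.

Take $t'=t+M^{-1/2}$. For large $M_0$ we have $6M^{-13}e^{-\sqrt M}\le M^{-26}$. Use \eqref{step} for $\tau\ge s_0^2e^{\sqrt M}$, and monotonicity for smaller $\tau$. We conclude that
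\begin{equation}\label{induct}
\mathrm H(t,M,Q)\ \Longrightarrow\ \mathrm H\big(t+M^{-1/2},\ M^2,\ CM^2Q+C_Te^{2dM}\big).
\end{equation}

\emph{Step 3: iteration.} Put $M_{j+1}=M_j^2$, $t_0=1/4$ and $t_{j+1}=t_j+M_j^{-1/2}$. Take $M_0$ so large that all $t_j\le1/2$. Only now choose $\eta$, with $3\eta^2\le M_0^{-13}$. Then \eqref{apriori} gives $\mathrm H(t_0,M_0,Q_0)$ for some finite $Q_0$. By \eqref{induct} and induction, $\mathrm H(t_j,M_j,Q_j)$ holds with
$$Q_j\le C_T'\exp\big(2d\sqrt{M_j}\big).$$
Apply \eqref{step} with $M=M_j$, $t=t_j$, $t'=1-\delta$ and $\lambda_0=s_0^2$. Define $s_j^2=s_0^2e^{M_j(1-\delta-t_j)}$. Since $1+2\delta-t_j\le(1+8\delta)(1-\delta-t_j)$, we obtain
$$\int_{1-\delta<|y|^2<1}F(y,s_j^2)\,dy\le C_Ts_j^{2d(1+9\delta)}=C_Ts_j^{2\kappa+9/2}.$$
Hence $\sum_js_j^{-5}\norm{m(y,s_j)}_\g^2$ is integrable on this shell, and \eqref{growth} follows.
\done

\pf{Lemma \ref{lem:vanish}} We first construct a potential for $u=(E,H)$ that vanishes to order $5/2$ at $y$. Work near $\overline{B(y,1/3)}\subset\cA$. Since $\nabla\cdot E$ is bounded, there is $\phi\in C^{1,1/2}$ with $\Delta\phi=\nabla\cdot E$. The field $A=E-\nabla\phi$ has zero divergence and curl $i\omega\mu_1H\in C^{1/2}$, so $A\in C^{1,1/2}$. The matrix $\nabla A(y)$ is trace free, and it is symmetric because $H(y)=0$. After adding a harmonic polynomial of degree two to $\phi$, we may assume
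$$\phi(y)=0,\qquad A(y)=0,\qquad \nabla A(y)=0.$$
Then $\nabla\phi(y)=E(y)=0$ as well. Write $H=A'+\nabla\phi'$ in the same way. By \eqref{potentials}, the Lipschitz field $v=(-i\omega\mu_1\phi',A,i\omega\gamma_1\phi,A')$ satisfies $Pv=Vv$. Also $|v(x)|\le C_u|x-y|^{3/2}$, where $C_u$ may depend on $u$ and $y$.

Let $\mathcal C=-\sum P_j\partial_j\Phi$ be the fundamental solution of $P$, and set
$$Z(x)=\int_{B(y,1/3)}\Big[\mathcal C(x-x')-\sum_{|\beta|\le2}\frac{(x-y)^\beta}{\beta!}\partial^\beta\mathcal C(y-x')\Big]v(x')\,dx'.$$
The subtracted polynomial is annihilated by $P$. So $PZ=v$, $Z\in H^2_{\rm loc}$, $\cL Z=0$ and $\pi Z=u$ in $B(y,1/3)$. Splitting the integral at $|x'-y|=2|x-y|$ gives $|Z(x)|\le C_u|x-y|^{5/2}$.

Let $\vartheta\in C_c^\infty(B(y,1/4))$ equal $1$ on $B(y,1/8)$. By Lemma \ref{lem:special}, solve $\cL Y=\cL(\vartheta Z)$ with $\Pi Y_{y,s}=0$. The source vanishes on $B(y,1/8)$, so $\norm{Y_{y,s}}_\g\le C_us^{3/2}e^{-s^2/256}$. Put $Z'=\vartheta Z-Y$, so that $\cL Z'=0$. By \eqref{moments},
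$$|T\pi Z'(y)|\le\norm{m(y,s)}_\g\norm{(\vartheta Z)_{y,s}}_\g\le C_us^{-5/2}\norm{m(y,s)}_\g.$$
On $B(y,1/8)$ we have $u-\pi Z'=\pi Y$ and $\cL Y=0$. So \eqref{transfer} and \eqref{localbound} give
$$|Tu(y)-T\pi Z'(y)|\le C_us^{3/2}e^{(\eta^2-1/256)s^2}.$$
Since $\eta<1/20$, both bounds tend to zero along $s=s_j$.
\done

\pf{Theorem \ref{theo:local}} Fix $\eta$ as in Proposition \ref{prop:growth}. We show that the pulled-back pairs agree near $e_3$.

Let $y\in\cA'$, and let $q$ be a harmonic polynomial. By \eqref{special} and elliptic regularity, $(\cZ_{y,s}q)_{y,s}\to q$ in $H^2_{\rm loc}$ as $s\to\infty$. Write $Pq=(a,A,a',A')$. By \eqref{potentials} and interior estimates for solutions,
\begin{equation}\label{blowup}
s^{-2}(\pi\cZ_{y,s}q)_{y,s}\longrightarrow\Big(\frac{\nabla a'}{i\omega\gamma_1(y)},\ -\frac{\nabla a}{i\omega\mu_1(y)}\Big)
\end{equation}
locally uniformly. Here $a$ and $a'$ can be any two harmonic polynomials. Indeed, $c_1:\cH_{k+1}\to\cH_k$ is onto, since its adjoint $b_1$ is injective by \eqref{gram}.

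Taking $a,a'$ linear, we find six solutions on $\cA$ whose values at $e_3$ are linearly independent. Let $\mathbf u$ be the matrix with these columns. On a small ball $B$ about $e_3$, put $T_0=(T\mathbf u)\mathbf u^{-1}$. This matrix belongs to $W^{1,r}(B)$ for every $r<\infty$. For any solution $u$, the solution $u-\mathbf u\,\mathbf u(y)^{-1}u(y)$ vanishes at $y$. Lemma \ref{lem:vanish} for $|y|<1$, and \eqref{transfer} for $|y|>1$, give
$$Tu(y)=T_0(y)u(y)$$
for almost every $y\in B$. By continuity this holds for every $y\in B$.

Apply this identity to the solutions in \eqref{blowup}. Their images under $T$ solve the second system, so both parts of the rescaled limit are curl free. Take $a,a'$ quadratic. We find that each $3\times3$ block $X$ of $T_0(y)$ makes $XY$ symmetric for every symmetric trace-free matrix $Y$. Diagonal matrices $Y$ show that $X$ is diagonal. The same holds in every orthonormal basis, so $X$ is scalar. Thus
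$$T(E,H)=(t_{11}E+t_{12}H,\ t_{21}E+t_{22}H)\qquad\text{on }B,$$
with scalar functions $t_{ij}\in W^{1,r}(B)$.

Insert this in the second system and use the first system for $(E,H)$. For $i=1,2$ we get, almost everywhere,
$$\nabla t_{i1}\times E+\nabla t_{i2}\times H=\alpha_iE+\beta_iH,$$
where the scalar functions $\alpha_i,\beta_i$ do not depend on the solution. The columns of $\mathbf u$ span $\C^6$, so this holds for all vectors $E,H$. A skew matrix that is also scalar is zero. Hence all $t_{ij}$ are constant. Since $T_0=I$ for $|y|>1$, we have $T_0=I$ on $B$. The invertible matrix $\mathbf u$ therefore solves both systems. Subtracting them gives $\mu_1=\mu_2$ and $\gamma_1=\gamma_2$ on $B$.
\done

\section{Proof of uniqueness}

For an admissible medium, let $\cM_j$ act in $L^2(\Omega_j;\C^6)$ with domain $H_0(\Omega_j;\mathrm{curl})\times H(\Omega_j;\mathrm{curl})$. Here $H_0$ means zero tangential trace. This operator is symmetric.

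Say that two media are \emph{matched} on an open set $W\subset\Omega_1\cap\Omega_2$ if the following holds. For each $u_1$ in the domain of $\cM_1$ with $\cM_1u_1=0$ outside $W$, there is $u_2$ in the domain of $\cM_2$ with $\cM_2u_2=0$ outside $W$ and $u_2=u_1$ on $W$. This property does not involve the coefficients on $W$.

\begin{lemma}\label{lem:resolvent}
Let two admissible media be matched on $W$, and let $O\subset W$ be a ball. Suppose their coefficients agree on a connected open set $\cU$ with $W\subset\cU\subset\Omega_1\cap\Omega_2$. Then there are bounded symmetric operators $\cR_j$ on $L^2(\Omega_j;\C^6)$, with values in the domain of $\cM_j$, such that $\cM_j\cR_jf=f$ outside $O$ and
$$\cR_1f=\cR_2f\ \text{ on }\cU\qquad\text{for all }f\in L^2(\cU).$$
Moreover, the media are matched on $\cU$, in either order.
\end{lemma}

\begin{lemma}\label{lem:interface}
In the setting of Lemma \ref{lem:resolvent}, let $D\subset\Omega_2\setminus\overline O$ be a split cylinder whose upper side lies in $\cU$. Suppose the second pair is Lipschitz on each side. Suppose also that the lower side either lies outside $\Omega_1$, or lies in $\Omega_1$ with the first pair Lipschitz on it. Then the second alternative holds, and the two pairs have the same traces on $\Sigma$ from below.
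\end{lemma}

\pf{Lemma \ref{lem:resolvent}} We first check that $\cM_j$ is Fredholm of index zero. The operator $\mathcal C(E,H)=(\nabla\times H,\nabla\times E)$ is self-adjoint on the same domain. On a bounded Lipschitz domain, the spaces $H_0(\mathrm{curl})\cap H(\mathrm{div})$ and $H(\mathrm{curl})\cap H_0(\mathrm{div})$ embed compactly in $L^2$ \cite{W}. So $\mathcal C$ has a compact inverse on $(\ker\mathcal C)^\perp$. The kernel of $\mathcal C$ is a product of an electric and a magnetic subspace. The compression of $i\omega\operatorname{diag}(\gamma_j,-\mu_j)$ to it is invertible by the Lax--Milgram lemma. Hence $\cM_j$ is a compact perturbation of a triangular isomorphism.

Let $w_1,\dots,w_n$ be a basis of $\ker\cM_j$. By Lemma \ref{lem:ucp}, their restrictions to $O$ are linearly independent. Define the symmetric operator
$$\mathcal B_ju=\sum_i\Big(\int_Ou\cdot\overline{w_i}\Big)1_O\overline{w_i}.$$
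If $(\cM_j+\mathcal B_j)u=0$, pairing with each $w_i$ gives $\mathcal B_ju=0$. Then $u\in\ker\cM_j$, and so $u=0$. Thus $\cM_j+\mathcal B_j$ is invertible. Put $\mathcal B=(1-t)\mathcal B_1+t\mathcal B_2$. Since $\mathcal B_1-\mathcal B_2$ has finite rank, both $\cM_j+\mathcal B$ are invertible for all but finitely many $t$. Fix such a $t$, and let $\cR_j=(\cM_j+\mathcal B)^{-1}$.

Let $f\in L^2(W)$. The field $u_2$ matched with $u_1=\cR_1f$ solves $(\cM_2+\mathcal B)u_2=f$. Hence $\cR_1f=\cR_2f$ on $W$. Their difference is then a solution on $\cU$, so it vanishes on $\cU$ by Lemma \ref{lem:ucp}. By symmetry, $\cR_1f=\cR_2f$ on $W$ for all $f\in L^2(\cU)$. A second use of Lemma \ref{lem:ucp} extends this equality to $\cU$.

Finally, if $\cM_1u_1$ vanishes outside $\cU$, then $u_2=\cR_2(\cM_1+\mathcal B)u_1$ matches $u_1$ on $\cU$. The same argument works with the indices exchanged.
\done

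\pf{Lemma \ref{lem:interface}} We use sources concentrating at the interface, in the spirit of \cite{I88,A}. Let $p\in\Sigma$ be a point where the graph is differentiable. Choose coordinates in which $p=0$ and the upper side is tangent to $\R^3_+=\{x_3>0\}$. Let $J$ be a smooth vector field supported in a closed ball in $\R^3_+$, with $\int J\ne0$. For small $r$, the source $f_r=r^{-3/2}(J(\cdot/r),0)$ is supported in $\cU$.

Let $E_{j,r}(x)$ be the electric part of $r^{3/2}(\cR_jf_r)(rx)$, extended by zero. These fields are bounded in $L^2(\R^3)$, and their curls are $O(r)$ in $L^2$ on compact sets. For $j=1$ this is true in both alternatives, by the boundary condition. Along a subsequence, $E_{j,r}$ converges weakly to a gradient $\nabla\phi_j\in L^2(\R^3)$, and $\nabla\phi_1=\nabla\phi_2$ on $\R^3_+$.

Let $\gamma^+$ be the common trace at $p$ from above, and let $\gamma_j^-$ be the traces from below. Taking the divergence of the first Maxwell equation and passing to the limit gives
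\begin{equation}\label{static}
i\omega\nabla\cdot\big((\gamma^+1_{\R^3_+}+\gamma_j^-1_{\R^3_-})\nabla\phi_j\big)=\nabla\cdot J
\end{equation}
for $j=2$, and also for $j=1$ in the second alternative. In the first alternative, $\nabla\phi_1=0$ on $\R^3_-$. In either case $\phi_1-\phi_2$ is harmonic on $\R^3_-$, has finite energy, and is constant on the boundary plane. So $\nabla\phi_1=\nabla\phi_2$ everywhere.

The function $\phi_2$ is not constant on $\R^3_-$. Otherwise $i\omega\gamma^+\Delta\phi_2=\nabla\cdot J$ in $\R^3$, and $\phi_2$ is constant outside a ball by analyticity. Testing with linear functions would then give $\int J=0$. This excludes the first alternative.

Subtract the two equations \eqref{static} and test with $\overline{\phi_2}$. We get $(\gamma_1^--\gamma_2^-)\int_{\R^3_-}|\nabla\phi_2|^2=0$, so $\gamma_1^-=\gamma_2^-$. The same argument with magnetic sources and magnetic fields gives $\mu_1^-=\mu_2^-$. Points of differentiability are dense in $\Sigma$, and the traces are continuous.
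\done

\pf{Theorem \ref{theo:main}} \emph{Step 1: a common extension.} In a split cylinder contained in $\mathcal O$, write both domains as $\{x_3<\varphi(x')\}$. Let $\psi\ge0$ be a small smooth function that is positive exactly on a small disc. Attach to both domains the cap $\Omega_0=\{\varphi<x_3<\varphi+\psi\}$, together with its base $\Gamma_0$, and put $\mu_j=\gamma_j=1$ on $\Omega_0$. We obtain admissible media on domains $\widetilde\Omega_j$; the rim of $\Gamma_0$ is added to the exceptional sets.

These media are matched on $\Omega_0$. Indeed, let $u_1$ be in the domain of $\cM_1$ and solve \eqref{maxwell} on $\Omega_1$. Its electric trace on $\partial\Omega_1$ is supported in $\overline{\Gamma_0}\subset\Gamma$. By hypothesis there is a solution of the second system on $\Omega_2$ with the same Cauchy data. Glue it to $u_1|_{\Omega_0}$. The tangential traces agree, so the resulting field lies in the domain of $\cM_2$.

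Consider the largest open subset of $\widetilde\Omega_1\cap\widetilde\Omega_2$ on which the two pairs agree almost everywhere. Let $\cU$ be its component containing $\Omega_0$. Lemma \ref{lem:resolvent} applies, with a ball $O\Subset\Omega_0$. Let $S$ be the union of the two exceptional sets. We claim that
\begin{equation}\label{claim}
\partial\cU\cap\widetilde\Omega_j\subset S,\qquad j=1,2.
\end{equation}
Since $\widetilde\Omega_j\setminus S$ is connected, \eqref{claim} gives $\widetilde\Omega_j\setminus S\subset\cU$. The two Lipschitz domains then have the same closure, so they coincide, and the theorem follows.

By symmetry it suffices to treat $j=2$. Suppose that $p\in\partial\cU\cap\widetilde\Omega_2$ and $p\notin S$. Let $\Sigma_1$ and $\Sigma_2$ be the graphs through $p$ given by Definition \ref{def:medium}. We work in a small neighbourhood of $p$ inside $\widetilde\Omega_2\setminus\overline O$.

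\emph{Step 2: away from the graphs.} Suppose that some point of $\partial\cU$ in this neighbourhood lies on neither graph. Near that point both pairs are defined and Lipschitz. Choose a point of $\cU$ very close to it. The largest ball in $\cU$ about the chosen point touches $\partial\cU$ at some $p'$. After shrinking the ball, Theorem \ref{theo:local} applies and shows that the pairs agree near $p'$. Then $p'\in\cU$, which is impossible. Hence $\partial\cU\subset\Sigma_1\cup\Sigma_2$ near $p$.

\emph{Step 3: reduction to one graph.} If some point of $\partial\cU$ near $p$ lies on only one graph, take a small split cylinder $D$ for that graph, centred at that point and missing the other graph. Otherwise $\partial\cU\subset\Sigma_1\cap\Sigma_2$ near $p$, and we take a small cylinder $D$ for $\Sigma_1$ centred at $p$. In both cases $\partial\cU\cap D$ is contained in the graph $\Sigma$ of $D$.

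Each side of $D$ is therefore contained in $\cU$ or disjoint from it. At least one side is contained in $\cU$. If both were, the centre would belong to $\cU$. So exactly one side, which we call the upper side, lies in $\cU$, and $\Sigma=\partial\cU\cap D$. In the second case this gives $\Sigma\subset\Sigma_2$, and the two graphs coincide near $p$ by invariance of domain. After shrinking $D$, neither side meets $\Sigma_1\cup\Sigma_2$. Lemma \ref{lem:interface} now shows that $D\subset\widetilde\Omega_1$, and that the two pairs have the same traces on $\Sigma$ from below.

\emph{Step 4: crossing the graph.} Extend these common traces to the upper side, constant along vertical lines. Using a cutoff supported in $D$, change both pairs on the upper side, in the same way, so that they equal this extension near the centre of $D$. The new media are admissible, they agree on $\cU$, and both are Lipschitz near the centre. Only the coefficients on $\cU$ were changed, so the new media are still matched on $\cU$. Apply Lemma \ref{lem:resolvent} to them with $W=\cU$.

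Choose a small ball in the upper side that touches $\Sigma$ at a point $p'$ near the centre. By Theorem \ref{theo:local}, the new pairs agree near $p'$. Hence the original pairs agree almost everywhere near $p'$, and $p'\in\cU$. This contradicts $\Sigma\subset\partial\cU$, and proves \eqref{claim}.
\done

\end{document}
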